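\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\ndeg}{ndeg}
\DeclareMathOperator{\ddeg}{ddeg}
\DeclareMathOperator{\mul}{mul}

\begin{document}

\title{On the Envelope Property of Singular Solutions of Algebraic
Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We settle the envelope problem for the essential singular components,
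of arbitrary order, of an ordinary algebraic differential equation. We
prove that the generic solutions in a singular component of order $m$
are envelopes, with contact of order at least $m+1$, of solutions lying
in components of higher order. The tangent solutions exist along every
ray issuing from a generic point, and we give a combinatorial formula
for their maximal contact exponent.

We also show that the enveloped solutions cannot always be taken in the
general solution, as they are in Hamburger's classical theorem. For
every $n$ we construct an equation of order $n$ with components of all
orders, such that none of those of order at most $n-2$ is an envelope
of the general solution.
\end{abstract}

\section{Introduction}

The object of this paper is an implicit ordinary differential equation
\begin{equation}\label{eq}
F(x,Y,Y',\ldots,Y^{(n)})=0,
\end{equation}
where $F$ is an irreducible differential polynomial of order $n\ge1$
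with meromorphic coefficients. By the work of Ritt (\cite{ritt36},
\cite{ritt}), its solutions are distributed among finitely many
irreducible components. One of them, the \emph{general solution}, has
order $n$. The others are the \emph{essential singular components}, and
each is the general solution of an equation of some order $m<n$.

The basic example is $Y'^2-4Y=0$, whose singular solution $Y=0$ is the
envelope of the parabolas $(x-a)^2$. The \emph{envelope problem} asks
whether this picture is general: is a generic solution in an essential
singular component touched, at each of its generic points, by another
solution of (\ref{eq})? And can the latter be found in the general
solution?

Hamburger's results give an affirmative answer for first order
equations \cite{ham93} and, more generally, for $m=n-1$ \cite{ham00}.
In that case the tangent solutions are convergent Puiseux series and
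the contact has order $n$. Ritt proved an analogue for first order
partial differential equations \cite{ritt45}, studied the singular
solutions of certain second order equations \cite{ritt46}, and included
the envelope property among the questions which close his book
\cite[Appendix]{ritt}. The algebraic side of the subject is well
understood: the components are characterized by the Low Power Theorem
(\cite{ritt36}, \cite{levi}, \cite{kolchin}) and can be computed (see
\cite{hubert}, where their enveloping properties are also discussed).
However, we know of no general envelope theorem for $m\le n-2$.

The main invariant we use is a rational number $\rho(\fP)$ attached to
a singular component $\fP$, which we call its \emph{contact exponent}.
It is a slope of a Newton polygon, of the kind considered in
\cite{fine}, \cite{gs} and \cite{cano}. If $\fP$ has order $m$ and $p$
is the multiplicity of $F$ along $\fP$, then
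\[
m+1<\rho(\fP)\le n+p\,(n-m).
\]
We answer the first question in the affirmative for all $m$ and $n$.
Along every ray issuing from a generic point, a generic solution in
$\fP$ is touched with exponent exactly $\rho(\fP)$ by a solution which
is analytic on an open segment of the ray and lies in a component of
order greater than $m$ (Theorem \ref{envelope}). No larger exponent is
possible (Theorem \ref{unique}).

Puiseux series do not suffice for this purpose, since iterated
logarithms of any depth may occur in the leading term (Example 2).
We obtain the tangent solutions from the existence theory in Hardy
fields of Aschenbrenner, van den Dries and van der Hoeven (\cite{adh},
\cite{adh2}), which is the one deep analytic tool of the paper.

The answer to the second question is negative for every pair
$m\le n-2$ (Theorem \ref{tower}). For instance, $Y=0$ is an essential
singular component of
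\[
(2YY''-Y'^2)^2-Y'^2+4Y=0,
\]
but a member of the general solution can meet it only with slope
$\pm1$.

Section \ref{prelim} collects the facts we need from differential
algebra and fixes the meaning of contact. The exponent $\rho(\fP)$ is
introduced in Section \ref{exponent}, where it is shown to bound the
contact of any solution. Section \ref{existence} contains the envelope
theorem, and Section \ref{general} the counterexamples concerning the
general solution. Partial differential equations are not treated.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

Let $\cF\supseteq\C$ be a differential field of meromorphic functions
on a connected open set $\Omega\subseteq\C$, and let $\cF\{Y\}$ be the
ring of differential polynomials over $\cF$. We write $[A]$ for the
differential ideal generated by $A$. For
$\alpha=(\alpha_0,\ldots,\alpha_n)\in\N_0^{n+1}$ we set
\[
Z^\alpha:=\prod_{k=0}^n (Z^{(k)})^{\alpha_k},\qquad
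|\alpha|:=\sum_k\alpha_k,\qquad \|\alpha\|:=\sum_k k\alpha_k .
\]
The last two numbers are the \emph{degree} and the \emph{weight} of
$Z^\alpha$.

If $A$ is irreducible of order $m$, its separant is
$S_A:=\partial A/\partial Y^{(m)}$, and $\fP_A:=[A]:S_A^\infty$ is a
prime differential ideal which satisfies
\begin{equation}\label{contraction}
\fP_A\cap\cF[Y,\ldots,Y^{(m)}]=(A).
\end{equation}
We say that $\fP_A$ has order $m$. Its zeros form the \emph{general
solution} of $A$.

\subsection{Singular components}

The \emph{components} of $F$ are the minimal prime differential ideals
containing $F$. They are finite in number. One of them is $\fP_F$, and
each of the others, called (essential) \emph{singular components}, is
of the form $\fP_A$ with $A$ irreducible of order less than $n$. These
facts, as well as the following one, can be found in
\cite[Chapters II and III]{ritt} and \cite[Chapter IV]{kolchin}.

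\begin{theorem}[Low Power Theorem]\label{lpt}
Let $A$ be irreducible of order $m<n$. Then $\fP_A$ is a component of
$F$ if and only if there exist integers $p\ge1$, $\kappa\ge0$ and a
differential polynomial $C\notin\fP_A$ such that
\begin{equation}\label{prep}
S_A^{\kappa}\,F\equiv C\,A^p \pmod{[A]^{p+1}}.
\end{equation}
\end{theorem}

\subsection{Contact along a ray}

We work on a ray issuing from a point $x_0\in\Omega$. After a
translation and a rotation we may assume that $x_0=0$ and that the ray
is the positive real axis. A \emph{solution along the ray} is a germ at
$0^+$ of a complex valued $C^\infty$ function satisfying (\ref{eq}).

For $\sigma\in\mathbb R$, let $\cO_\sigma$ be the space of $C^\infty$
germs $z$ at $0^+$ such that
\[
z^{(k)}(x)=O(x^{\sigma-k})\qquad\hbox{for every } k\in\N_0 .
\]
In terms of the derivation $\delta:=-x\,d/dx$, this means that
$\delta^kz=O(x^\sigma)$ for every $k$. We have
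$\cO_\sigma\cO_\tau\subseteq\cO_{\sigma+\tau}$, the derivative maps
$\cO_\sigma$ into $\cO_{\sigma-1}$, and functions holomorphic at $0$
lie in $\cO_0$.

\begin{definition}
Let $u$ be holomorphic at $x_0$ and let $y$ be a solution along a ray
issuing from $x_0$. The \emph{contact exponent} of $y$ with $u$ is
\[
c(y,u):=\sup\{\sigma : y-u\in\cO_\sigma\}.
\]
\end{definition}

If $y-u$ is a convergent Puiseux series, $c(y,u)$ is its order of
vanishing. In general, $c(y,u)>r$ implies that
$y^{(k)}\to u^{(k)}(x_0)$ for $0\le k\le r$, so that $y$ and $u$ have
contact of order $r$ in the usual sense.

The following vanishing criterion will be used twice.

\begin{lemma}\label{vanishing}
Let $\zeta\in\cO_\eta$ with $\eta>0$, and for small $a>0$ set
\[
M_k(a):=\max_{0\le j\le k}\ \sup_{0<x\le a}|\delta^j\zeta(x)| .
\]
Suppose that $M_0(a)=O(M_k(a)^\gamma)$ as $a\to0$, for some $k$ and
some $\gamma>1$. Then the germ $\zeta$ is zero.
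\end{lemma}

\begin{proof}
Choose $N>k$ such that $\gamma':=\gamma(1-k/N)>1$. For small $a$ we
have $M_N(a)\le1$. In the variable $s=-\log x$, the interval $(0,a]$
becomes a half-line and $\delta=d/ds$. The Landau--Kolmogorov
inequality on a half-line gives
\[
\sup|\delta^j\zeta|\le
c_N\,(\sup|\zeta|)^{1-j/N}(\sup|\delta^N\zeta|)^{j/N}
\qquad(0\le j\le N),
\]
with $c_N$ independent of $a$. Hence $M_k(a)=O(M_0(a)^{1-k/N})$, and so
$M_0(a)=O(M_0(a)^{\gamma'})$. Since $M_0(a)\to0$, this forces
$M_0(a)=0$ for small $a$.
\end{proof}

\section{The contact exponent of a singular component}\label{exponent}

In this section and the next we fix a singular component $\fP=\fP_A$ of
$F$, of order $m$, together with a congruence (\ref{prep}).

\subsection{A combinatorial definition}

Write the Taylor expansion of $F$ as
\[
F(Y+Z)=\sum_\alpha F_\alpha(Y)\,Z^\alpha,\qquad F_\alpha\in\cF\{Y\},
\]
and let $\cS:=\{\alpha : F_\alpha\notin\fP\}$ be its support along
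$\fP$.

\begin{lemma}\label{lowest}
Let $u$ be a zero of $\fP$ in a differential field extension of $\cF$,
with $S_A(u)C(u)\ne0$, and let
$L_uZ:=\sum_{k\le m}\frac{\partial A}{\partial Y^{(k)}}(u)\,Z^{(k)}$.
The homogeneous part of lowest degree of $F(u+Z)$ is
$C(u)S_A(u)^{-\kappa}(L_uZ)^p$.

In particular, every $\alpha\in\cS$ satisfies $|\alpha|\ge p$, and if
$|\alpha|=p$ then $Z^\alpha$ involves only $Z,\ldots,Z^{(m)}$.
\end{lemma}

\begin{proof}
The polynomial $A(u+Z)$ has no constant term, and its linear part is
$L_uZ\ne0$. Thus the substitution $Y=u+Z$ sends $[A]^{p+1}$ to
polynomials all of whose terms have degree greater than $p$. The first
assertion now follows from (\ref{prep}). For the second, apply the
first to a generic zero of $\fP$.
\end{proof}

\begin{lemma}\label{high}
There exists $\alpha\in\cS$ such that $|\alpha|>p$ and
$\|\alpha\|\ge(m+1)|\alpha|$.
\end{lemma}

\begin{proof}
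Regard $F$ as a polynomial in $Y^{(m+1)},\ldots,Y^{(n)}$ with
coefficients in $\cF[Y,\ldots,Y^{(m)}]$. Since $F$ is irreducible of
order $n>m$, one of these coefficients is not divisible by $A$, and by
(\ref{contraction}) it does not lie in $\fP$. Therefore, for a generic
zero $u$ of $\fP$, the polynomial
\[
F\big(x,u,\ldots,u^{(m)},\,u^{(m+1)}+Z^{(m+1)},\ldots,
u^{(n)}+Z^{(n)}\big)
\]
is nonzero. Any monomial $Z^\alpha$ occurring in it satisfies
$\alpha\in\cS$ and $\|\alpha\|\ge(m+1)|\alpha|$. As $p\ge1$, Lemma
\ref{lowest} shows that $|\alpha|>p$.
\end{proof}

\begin{definition}\label{defrho}
The \emph{contact exponent of the component} $\fP$ is
\[
\rho=\rho(\fP):=\max\Big\{\frac{\|\alpha\|-pm}{|\alpha|-p}\ :\
\alpha\in\cS,\ |\alpha|>p\Big\}.
\]
\end{definition}

We fix an index $\beta\in\cS$ at which this maximum is attained. By the
definition and Lemma \ref{lowest},
\begin{equation}\label{polygon}
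\rho|\alpha|-\|\alpha\|\ \ge\ p(\rho-m)\qquad
\hbox{for every }\alpha\in\cS,
\end{equation}
with equality for $\alpha=\beta$.

\begin{proposition}\label{bounds}
If $d$ is the total degree of $F$, then
\[
m+1+\frac{p}{d-p}\ \le\ \rho(\fP)\ \le\ n+p\,(n-m).
\]
\end{proposition}

\begin{proof}
For the index given by Lemma \ref{high}, the quotient in Definition
\ref{defrho} is at least $m+1+p/(|\alpha|-p)$. For every index, the
inequality $\|\alpha\|\le n|\alpha|$ bounds it by
$n+p(n-m)/(|\alpha|-p)$.
\end{proof}

\subsection{Uniqueness beyond the contact exponent}

We first make precise the word ``generic''. Let
$\fP_{B_1},\ldots,\fP_{B_h}$ be the components of $F$ of order at most
$m$ other than $\fP$. By (\ref{contraction}), no $B_i$ lies in $\fP$.
Hence
\[
T:=S_A\,C\,F_\beta\,B_1\cdots B_h\ \notin\ \fP .
\]

\begin{definition}
A pair $(u,x_0)$ is \emph{admissible} if $u$ and the coefficients of
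$F,A,C,B_1,\ldots,B_h$ are holomorphic at $x_0\in\Omega$, $A(u)=0$, and
$T(u)(x_0)\ne0$.
\end{definition}

In this situation $u$ is a zero of $\fP$, because $S_A(u)\ne0$.
Conversely, a holomorphic zero of $\fP$ which does not satisfy the
additional equation $T=0$ gives an admissible pair at all the points of
its domain outside a discrete set.

\begin{theorem}\label{unique}
Let $(u,x_0)$ be admissible, and let $y$ be a solution of (\ref{eq})
along a ray issuing from $x_0$. If $c(y,u)>\rho(\fP)$, then $y=u$.
\end{theorem}

\begin{proof}
Set $z:=y-u$ and $\zeta:=x^{-\rho}z$. Then $\zeta\in\cO_\eta$ for some
$\eta>0$. We use the notation of Lemma \ref{vanishing} and take $a\le1$
so small that $M_n(a)\le1$. All the estimates below hold on $(0,a]$,
with constants independent of $a$.

For $k\le n$ we have $z^{(k)}=O(x^{\rho-k}M_n(a))$. By (\ref{polygon}),
\[
z^\alpha=O\big(x^{p(\rho-m)}M_n(a)^{p+1}\big)
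\qquad\hbox{for }\alpha\in\cS,\ |\alpha|>p .
\]
Since $F(u+z)=0$ and $F_\alpha(u)=0$ for $\alpha\notin\cS$, Lemma
\ref{lowest} yields
\begin{equation}\label{Lz}
L_uz=O\big(x^{\rho-m}M_n(a)^{1+1/p}\big).
\end{equation}

Let $R(a):=\sup_{(0,a]}x^{m-\rho}|z^{(m)}|$, which is finite. The
functions $z,\ldots,z^{(m)}$ tend to $0$ at the origin, so integration
gives $|z^{(k)}|\le R(a)x^{\rho-k}$ for $k\le m$. The coefficients of
$L_u$ are bounded, and the leading one, $S_A(u)$, does not vanish at
$0$. Hence (\ref{Lz}) implies
\[
R(a)=O\big(M_n(a)^{1+1/p}+aR(a)\big).
\]
For small $a$ we obtain $M_0(a)\le R(a)=O(M_n(a)^{1+1/p})$, and Lemma
\ref{vanishing} shows that $z=0$.
\end{proof}

\section{Singular components as envelopes}\label{existence}

This section is devoted to the following result.

\begin{theorem}\label{envelope}
Let $\fP$ be a singular component of $F$ of order $m$, and let
$(u,x_0)$ be admissible. Along every ray issuing from $x_0$ there is a
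solution $y\ne u$ of (\ref{eq}) such that:
\begin{enumerate}
\item $y$ is analytic on an open segment of the ray with endpoint
$x_0$;
\item $c(y,u)=\rho(\fP)$, and in particular $y$ and $u$ have contact of
order at least $m+1$ at $x_0$;
\item $y$ is a zero of a component of $F$ of order greater than $m$,
and of no component of order at most $m$.
\end{enumerate}
\end{theorem}

The proof requires some material on Hardy fields, which we recall
first.

\subsection{Newton degrees in Hardy fields}

A \emph{Hardy field} is a field of germs at $t=+\infty$ of real
functions which is closed under $\partial:=d/dt$. Put $t:=1/x$. The
convergent real Laurent series in $x$ form a Hardy field, and we choose
a maximal Hardy field $H$ containing it. The field $H$ is real closed,
and closed under exponentials and logarithms. The field of complex
valued germs $K:=H(i)$ contains all the functions meromorphic at $x=0$,
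and so it contains $\cF$ and $u$. A nonzero element of $K$ has no zeros
for large $t$.

We write $f\preceq g$ for $f=O(g)$, $f\prec g$ for $f=o(g)$, and
$f\asymp g$ if $f\preceq g\preceq f$. By l'H\^opital's rule, for
$f,g\in K$,
\begin{equation}\label{hopital}
g\preceq1,\quad 0\ne f\not\asymp1\qquad\Longrightarrow\qquad
\partial g\prec\partial f/f .
\end{equation}
Note that $\delta=t\partial$. Taking $f=t$, we see that $g\preceq1$
implies $\delta g\prec1$.

We use the following notions from \cite[Chapter 11]{adh}. Let
$P\in K\{Z\}$ be nonzero. Its \emph{multiplicity} $\mul P$ is the least
degree of its monomials. Its \emph{dominant degree} $\ddeg P$ is the
largest degree of a monomial whose coefficient is maximal for
$\preceq$. For $\fm,\phi\in K^\times$ we set
$P_{\times\fm}(Z):=P(\fm Z)$, and $P^\phi$ denotes $P$ rewritten in
terms of the derivation $\phi^{-1}\partial$. The element $\phi$ is
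\emph{active} if $\phi\succeq\partial f/f$ for some nonzero
$f\not\asymp1$. There is an active $\phi_0$ such that $\ddeg P^\phi$
takes the same value for all active $\phi\preceq\phi_0$. This value is
the \emph{Newton degree} $\ndeg P$.

\begin{theorem}[Aschenbrenner, van den Dries, van der Hoeven]
\label{adh}
Let $P\in K\{Z\}$ be nonzero and let $\fm\in K^\times$. If
$\ndeg P_{\times\fm}>\mul P$, then $P(z)=0$ for some nonzero $z\in K$
with $z\preceq\fm$.
\end{theorem}

This statement combines results of \cite{adh} and \cite{adh2}. By the
main theorem of \cite{adh2}, the field $H$ is $\omega$-free and
newtonian, and these properties pass to its algebraic closure $K$
\cite[\S\S11.7, 14.5]{adh}. Over such a field, the Newton diagram of
$P$ provides a nonzero $z_0\preceq\fm$ such that the asymptotic
equation $P(z_0+Z)=0$, $Z\prec z_0$, has positive Newton degree
\cite[\S\S13.5--13.8]{adh}. By \cite[\S14.5]{adh}, $P$ then has a zero
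$z\in K$ with $z-z_0\prec z_0$.

The hypothesis of Theorem \ref{adh} is verified in our situation by the
next lemma. The auxiliary factor $\ell$ is chosen larger than all the
powers of $\log t$ and smaller than all the positive powers of $t$. In
this way we need not determine the logarithmic factors of the solution.

\begin{lemma}\label{newton}
Let $(u,0)$ be admissible. Set $P(Z):=F(u+Z)$,
$\ell:=\exp\sqrt{\log t}$ and $\fm:=x^\rho\ell$. Then
$\ndeg P_{\times\fm}>p=\mul P$.
\end{lemma}

\begin{proof}
The equality $\mul P=p$ is part of Lemma \ref{lowest}. Consider the
ring
\[
\Lambda:=\{g\in K : g\preceq(\log t)^N\hbox{ for some }N\in\N_0\}.
\]
It is closed under $\delta$, since $\delta\log t=1$ and $\delta$
preserves boundedness. Every element of $K\setminus\Lambda$ strictly
dominates all the elements of $\Lambda$. Moreover, $\ell\notin\Lambda$
and $\delta\fm/\fm=-\rho+\frac12(\log t)^{-1/2}\in\Lambda$.

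As $1/t$ is active, we can choose an active $\phi\preceq1/t$ such that
$\ndeg P_{\times\fm}=\ddeg (P_{\times\fm})^\phi$. Applying
(\ref{hopital}) to $g=1/\log t$, we get $\phi\succ1/(t\log^2t)$. Thus
$\psi:=t\phi$ is a unit of $\Lambda$. Let
$\widetilde\delta:=\phi^{-1}\partial$, so that
$\delta=\psi\widetilde\delta$.

The identity $x^{k+1}g^{(k+1)}=(-\delta-k)(x^kg^{(k)})$ shows, by
induction on $k$, that
\[
x^k(\fm Z)^{(k)}=\fm\,W_k,\qquad
W_k=\sum_{j\le k}c_{kj}\,\widetilde\delta^{\,j}Z,\qquad
c_{kj}\in\Lambda,\quad c_{kk}=(-\psi)^k .
\]
Hence the variables $W_0,\ldots,W_n$ and
$Z,\widetilde\delta Z,\ldots,\widetilde\delta^{\,n}Z$ are related by a
matrix in ${\rm GL}_{n+1}(\Lambda)$. A homogeneous polynomial has all
its coefficients in $\Lambda$ with respect to one of these sets of
variables if and only if it does with respect to the other. Now
\[
\frac{(P_{\times\fm})^\phi}{x^{p(\rho-m)}\ell^p}
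=\sum_{\alpha\in\cS}F_\alpha(u)\,
x^{\rho|\alpha|-\|\alpha\|-p(\rho-m)}\,\ell^{|\alpha|-p}\,
W_0^{\alpha_0}\cdots W_n^{\alpha_n}.
\]
There are no terms of degree less than $p$, and by (\ref{polygon})
those of degree $p$ have coefficients in $\Lambda$. The coefficient
corresponding to $\beta$ is $F_\beta(u)\ell^{|\beta|-p}$, which is not
in $\Lambda$ because $F_\beta(u)(0)\ne0$ and $|\beta|>p$. So, in the
variables $\widetilde\delta^{\,j}Z$ as well, the dominant coefficients
occur only in degrees greater than $p$.
\end{proof}

\subsection{The tangent solutions}

\begin{proof}[Proof of Theorem \ref{envelope}]
By Lemma \ref{newton} and Theorem \ref{adh}, there is a nonzero
$z\in K$ with $z\preceq x^\rho\ell$ such that $y:=u+z$ satisfies
$F(y)=0$. Let $\fQ\subset\cF\{Y\}$ be the ideal of the differential
polynomials vanishing at $y$. It is a prime differential ideal
containing $F$.

\smallskip
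1. Choose a nonzero $B\in\fQ$ of least order $r$, and of least degree
in $Y^{(r)}$ among those. Then $S_B(y)$ is a nonzero element of $K$.
On a small interval $(0,\varepsilon)$, the function $y$ is of class
$C^{r+1}$, the coefficients of $B$ are analytic, $B(y)=0$, and $S_B(y)$
has no zeros. By the Implicit Function Theorem, $y^{(r)}$ is locally a
holomorphic function of $x,y,\ldots,y^{(r-1)}$. Therefore $y$ is
analytic on $(0,\varepsilon)$.

\smallskip
2. For $\sigma<\rho$ we have $x^{-\sigma}z\prec1$, and hence
$\delta^k(x^{-\sigma}z)\prec1$ for every $k$. Thus $z\in\cO_\sigma$,
and $c(y,u)\ge\rho$. Since $z\ne0$, Theorem \ref{unique} gives
$c(y,u)=\rho$. This number exceeds $m+1$ by Proposition \ref{bounds}.

\smallskip
3. The ideal $\fQ$ contains some component of $F$, so it is enough to
show that none of $B_1,\ldots,B_h,A$ vanishes at $y$. Each $B_i$ has
order at most $m$, and so $B_i(y)$ tends to $B_i(u)(0)\ne0$.

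Suppose that $A(y)=0$. As $z,\ldots,z^{(m)}$ tend to $0$, the expansion
of $A(u+z)$ gives a relation $\sum_{k\le m}a_kz^{(k)}=0$, where the
$a_k$ are bounded and $a_m\to S_A(u)(0)\ne0$. Put
$R(a):=\sup_{(0,a]}|z^{(m)}|$. For $a\le1$ and $k<m$ we have
$|z^{(k)}|\le aR(a)$ on $(0,a]$. Hence $R(a)=O(aR(a))$, so that
$R(a)=0$ for small $a$. Then $z=0$, a contradiction.
\end{proof}

\begin{corollary}\label{maximal}
If no singular component of $F$ has larger order than $\fP$, then the
solution $y$ of Theorem \ref{envelope} belongs to the general solution
of $F$.
\end{corollary}

The hypothesis is automatic in Hamburger's case $m=n-1$. The next two
examples show that neither the order of contact nor the form of the
tangent solutions in that case carries over to smaller values of $m$.

\bigskip
\noindent\textbf{Example 1.} Let $m\le n-2$ and $q\ge3$, and consider
\[
F:=Y^{(m)}+(Y^{(m+1)})^q+(Y^{(m)})^{n-m}\,Y^{(n)} .
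\]
This polynomial is linear in $Y^{(n)}$ with coprime coefficients, hence
irreducible. By Theorem \ref{lpt}, $\fP=[Y^{(m)}]$ is a component, with
$p=1$. For its zeros $u$ we have $F(u+Z)=F(Z)$, and so
$\rho(\fP)=m+1+1/(q-1)$. Thus the contact exponent can be arbitrarily
close to $m+1$.

\bigskip
\noindent\textbf{Example 2.} Fix $r\ge1$. Define differential rational
functions $Y_k$ and derivations $D_k$ by
\[
Y_0:=Y,\quad Y_1:=\frac{Y'^2}{Y},\quad D_1:=Y'\frac{d}{dx},\qquad
Y_{k+1}:=D_kY_k,\quad D_{k+1}:=Y_kD_k\quad(k\ge1).
\]
By induction, each $Y_k$ with $k\ge1$ is homogeneous of positive
degree, and its reduced denominator is a positive power of $Y$. Write
$Y_{r+1}=Q/Y^e$ in lowest terms, so that $\deg Q>e\ge1$. Let $F$ be an
irreducible factor of $Y^e-Q$ in $\C\{Y\}$ vanishing at $0$. Its part
of lowest degree is a constant times a power of $Y$, and $Y$ does not
divide $F$. Hence $F$ has positive order and $[Y]$ is a singular
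component of $F$.

Set $\ell_1:=\log(1/x)$ and $\ell_{k+1}:=\log\ell_k$. We claim that
every zero $y\in K$ of $F$ with $0<c(y,0)<\infty$, in particular the
one constructed above, satisfies
\begin{equation}\label{logs}
y\ \asymp\ x^2\,\ell_1^{1/2}\,\ell_2^{1/4}\cdots\ell_r^{1/2^r}.
\end{equation}
Let $y_k:=Y_k(y)$ and write $f^\dagger:=f'/f$. Since $y_{r+1}=1$, all
of $y_0,\ldots,y_r$ are nonzero. The definitions give, for
$1\le k\le r$,
\[
D_k=\frac{y_k}{y_{k-1}^\dagger}\,\frac d{dx},\qquad
y_k\,y_k'=y_{k+1}\,y_{k-1}^\dagger .
\]
We first show by induction that $y_k\succ1$ for $1\le k\le r$. We know
that $y_{k-1}\not\asymp1$. If $y_k\preceq1$, then by (\ref{hopital})
the derivation $D_k$ sends bounded germs to germs tending to $0$. It
follows successively that $y_{k+1}\prec1$, that $D_{k+1}$ has the same
property, and so on. This contradicts $y_{r+1}=1$.

Next, suppose that $y_{k+1}^\dagger\prec y_k^\dagger$, which holds for
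$k=r$. Then
$(y_k^2/y_{k+1})'\sim2y_{k-1}^\dagger\sim2(\log|y_{k-1}|)'$, and
l'H\^opital's rule gives
\[
y_k^2/y_{k+1}\sim2\log|y_{k-1}|,\qquad
2y_k^\dagger\sim y_{k-1}^\dagger/\log|y_{k-1}|\prec y_{k-1}^\dagger .
\]
By descending induction these relations hold for all $1\le k\le r$. As
$\log|y|\asymp\ell_1$, they yield $\log|y_k|\asymp\ell_{k+1}$ and
$y_k^2\asymp y_{k+1}\ell_k$. Finally $y^\dagger\asymp1/x$, so
$y=y_1/(y^\dagger)^2\asymp x^2y_1$, and (\ref{logs}) follows. In
particular, no nonzero convergent Puiseux series vanishing at $0$ is a
solution of $F=0$.

\section{Envelopes and the general solution}\label{general}

We now show that the hypothesis of Corollary \ref{maximal} cannot be
removed.

\subsection{An equation of the second order}

The first counterexample has an explicit first integral. It therefore
requires no assumption on the way in which a solution approaches the
singular one.

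\begin{proposition}
The polynomial $F:=(2YY''-Y'^2)^2-Y'^2+4Y$ is irreducible, and $[Y]$ is
a singular component of $F$. If $y$ is a holomorphic function in the
general solution of $F$, then $y'^2\to1$ along every path of analytic
continuation on which $y\to0$.
\end{proposition}

\begin{proof}
Put $B:=2YY''-Y'^2$, so that $F=B^2-(Y'^2-4Y)$. This is a quadratic
polynomial in $Y''$ with leading coefficient $4Y^2$. It is irreducible,
because $Y'^2-4Y$ is not a square and $Y$ does not divide $F$. Since
$F\equiv4Y \pmod{[Y]^2}$, the ideal $[Y]$ is a component by Theorem
\ref{lpt}.

From $F'=2BB'-2Y'(Y''-2)$ and $2Y(Y''-2)=B+B^2-F$ we obtain
\[
YF'-Y'F=B\,\big(2YB'-Y'(1+B)\big).
\]
By (\ref{contraction}), $B\notin\fP_F$, and so the second factor lies
in $\fP_F$. Let $y$ be a holomorphic zero of $\fP_F$ and set $b:=B(y)$.
We have $y\ne0$, since $[Y]$ is a component distinct from $\fP_F$. The
relation $2yb'=y'(1+b)$ shows that $(1+b)^2/y$ is a constant. Hence
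$b\to-1$ whenever $y\to0$, and then $y'^2=4y+b^2\to1$.
\end{proof}

Here the solutions predicted by Theorem \ref{envelope} are the
parabolas $(x-x_0)^2$, which satisfy $F=0$ but lie outside the general
solution.

\subsection{Equations of arbitrary order}

In the following family, each singular component is touched only by
solutions of an equation of the next order.

\begin{theorem}\label{tower}
There exist irreducible polynomials $F_0,F_1,F_2,\ldots\in\C\{Y\}$,
with $F_j$ of order $j$, such that for all $m<n$:
\begin{enumerate}
\item $\fP_{F_m}$ is a component of $F_n$;
\item if $u$ is a solution of $F_m=0$ holomorphic at $x_0$, and $y$ is
a solution of $F_n=0$ along a ray issuing from $x_0$ with
$c(y,u)>m+1$, then $F_{m+1}(y)=0$;
\item if moreover $m\le n-2$, no such $y$ belongs to the general
solution of $F_n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Set $F_0:=Y$. Suppose that $F_0,\ldots,F_j$ have been constructed, and
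let $w_i$ be the largest weight of a monomial of $F_i$. For
$i=j-1,\ldots,0$ define successively
\[
N_{ij}:=w_j+2+\sum_{i<l<j}N_{lj}\,w_l ,
\]
and put
\[
G_j:=\prod_{i<j}F_i^{N_{ij}},\qquad
F_{j+1}:=F_j+\lambda_j\,(G_jF_j')^2 ,
\]
where $G_0=1$ and $\lambda_j\in\C^\times$ is chosen as follows.

The polynomial $F_{j+1}$ is quadratic in $Y^{(j+1)}$, with leading
coefficient $\lambda_j(G_jS_{F_j})^2$. It is irreducible over
$\C(Y,\ldots,Y^{(j)})$ because $F_j$ is not a square. An irreducible
factor of $G_jS_{F_j}$ does not divide $F_j$, so it divides $F_{j+1}$
for at most one value of $\lambda_j$. Avoiding finitely many values, we
obtain an irreducible polynomial $F_{j+1}$ of order $j+1$. Observe that
$F_{j+1}\in[F_j]$ and
\begin{equation}\label{factor}
F_{j+1}'=F_j'\,E_j,\qquad
E_j:=1+2\lambda_jG_j\,(G_jF_j')'\ \equiv\ 1\pmod{[F_j]} .
\end{equation}

\smallskip
1. It suffices to show that every component $\fP$ of $F_j$ is a
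component of $F_{j+1}$. We have $F_{j+1}\in\fP$. Let $\fQ\subseteq\fP$
be a prime differential ideal containing $F_{j+1}$. Since
$E_j\notin\fP$, the identity (\ref{factor}) gives $F_j'\in\fQ$. Then
$F_j\in\fQ$, and so $\fQ=\fP$.

\smallskip
2. We have $y-u\in\cO_{m+1}$. Hence $F_i(y)-F_i(u)\in\cO_1$ for
$i\le m$. Also $y\in\cO_0$. It follows that
\[
F_i(y)\in\cO_0\ \ (i<m),\qquad F_m(y)\in\cO_1,\qquad
F_i(y)\in\cO_{-w_i}\ \ (i>m).
\]
By the choice of $N_{mj}$, we conclude that $G_j(y)\in\cO_{w_j+2}$ for
every $j>m$.

Suppose that $j>m$ and $F_{j+1}(y)=0$. Put $f:=F_j(y)$ and
$\zeta:=x^{w_j+1}f\in\cO_1$. Then
\[
f'=-x^{-w_j-2}\big((w_j+1)\zeta+\delta\zeta\big).
\]
With the notation of Lemma \ref{vanishing}, this gives
$G_j(y)f'=O(M_1(a))$ on $(0,a]$, uniformly in $a$. The equation
$f=-\lambda_j(G_j(y)f')^2$ now implies $M_0(a)=O(M_1(a)^2)$, and the
lemma shows that $F_j(y)=0$. Starting from $F_n(y)=0$, we obtain
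$F_j(y)=0$ for $j=n,n-1,\ldots,m+1$.

\smallskip
3. If $m\le n-2$, we have just seen that $F_{n-1}(y)=0$, and so
$E_{n-1}(y)=1$. On the other hand, $F_{n-1}'$ has order $n$ and degree
one in $Y^{(n)}$, so by (\ref{contraction}) it does not lie in
$\fP_{F_n}$. Then (\ref{factor}) shows that $E_{n-1}\in\fP_{F_n}$.
Therefore $y$ is not a zero of $\fP_{F_n}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adh} M. Aschenbrenner, L. van den Dries, J. van der Hoeven,
\emph{Asymptotic Differential Algebra and Model Theory of Transseries}.
Ann. of Math. Studies 195, Princeton University Press, 2017.

\bibitem{adh2} M. Aschenbrenner, L. van den Dries, J. van der Hoeven,
Maximal Hardy fields. arXiv:2304.10846. See also, by the same authors,
The theory of maximal Hardy fields, arXiv:2408.05232.

\bibitem{cano} J. Cano, On the series defined by differential
equations, with an extension of the Puiseux polygon construction to
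these equations. \emph{Analysis} 13 (1993), 103--119.

\bibitem{fine} H. B. Fine, On the functions defined by differential
equations, with an extension of the Puiseux polygon construction to
these equations. \emph{Amer. J. Math.} 11 (1889), 317--328.

\bibitem{gs} D. Yu. Grigoriev, M. F. Singer, Solving ordinary
differential equations in terms of series with real exponents.
\emph{Trans. Amer. Math. Soc.} 327 (1991), 329--351.

\bibitem{ham93} M. Hamburger, \"Uber die singul\"aren L\"osungen der
algebraischen Differentialgleichungen erster Ordnung. \emph{J. Reine
Angew. Math.} 112 (1893), 205--246.

\bibitem{ham00} M. Hamburger, \"Uber die singul\"aren L\"osungen der
algebraischen Differentialgleichungen h\"oherer Ordnung. \emph{J. Reine
Angew. Math.} 121 (1900), 265--299.

\bibitem{hubert} E. Hubert, Essential components of an algebraic
differential equation. \emph{J. Symbolic Comput.} 28 (1999), 657--680.

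\bibitem{kolchin} E. R. Kolchin, \emph{Differential Algebra and
Algebraic Groups}. Academic Press, 1973.

\bibitem{levi} H. Levi, On the structure of differential polynomials
and on their theory of ideals. \emph{Trans. Amer. Math. Soc.} 51
(1942), 532--568.

\bibitem{ritt36} J. F. Ritt, On the singular solutions of algebraic
differential equations. \emph{Ann. of Math.} 37 (1936), 552--617.

\bibitem{ritt45} J. F. Ritt, Analytical theory of singular solutions of
partial differential equations of the first order. \emph{Ann. of Math.}
46 (1945), 120--143.

\bibitem{ritt46} J. F. Ritt, On the singular solutions of certain
differential equations of the second order. \emph{Proc. Nat. Acad. Sci.
U.S.A.} 32 (1946), 255--258.

\bibitem{ritt} J. F. Ritt, \emph{Differential Algebra}. Amer. Math.
Soc. Colloq. Publ. 33, 1950.

\end{thebibliography}

\end{document}
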